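# Flat connections on manifold bundles over surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every smooth fibre bundle over a closed orientable surface of genus at least two admits a flat connection, provided that its fibre is closed, simply connected, and of dimension at least three. No assumption is made on the monodromy. For an arbitrary closed connected fibre of dimension at least four the same holds if the genus is at least three and the monodromy acts on the fundamental group of the fibre through a finite group of outer automorphisms. From genus four on it suffices that this group has no nonabelian free subgroup. It follows that every homomorphism from a hyperbolic surface group to the mapping class group of a closed simply connected manifold of dimension at least three lifts to the diffeomorphism group.

**Table of contents**

1. Introduction
2. Bundles and group extensions
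3. Thin repellers
4. Generic pairs
5. Prescribing a commutator
6. Moving and absorbing the error
7. Existence of flat connections

## 1. Introduction

For a closed manifold $M$ the group $\operatorname{Diff}(M)$ is a regular Lie group. By [8], 6.2, a flat connection on a principal bundle with such a structure group integrates to a horizontal foliation, so the bundle comes from a representation of the fundamental group of the base. This leaves open which bundles carry a flat connection at all. The first base for which the question has content is a closed surface.

For circle bundles the answer is the inequality of Milnor [12] and Wood [16]. For other fibres much less is known; see the discussion in [9] and the survey [10]. Morita [13] found non-flat surface bundles over bases of higher dimension. Kotschick and Morita [7] showed that a surface bundle over a surface becomes flat after enough trivial handles are added to the base. Whether these handles are needed is asked in [1]. The bounds on commutator length in [2] and [15] limit the number of handles needed to express an element of the identity component of $\operatorname{Diff}(M)$. They do not treat handles with prescribed monodromy.

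We prove that, for a large class of fibres, no handle has to be added, whatever the monodromy. Let $S$ be a closed orientable surface of genus $h$, and let $M$ be closed and connected of dimension $n$. A smooth $M$-bundle over $S$ is flat in each of the following cases (7.1 and 7.3):

- $M$ is simply connected, $n\ge3$, and $h\ge2$.
- The image of $\pi_1(S)$ in $\operatorname{Out}(\pi_1M)$ is finite, $n\ge4$, and $h\ge3$.
- This image contains no nonabelian free subgroup, $n\ge4$, and $h\ge4$.

Thus there is no inequality of Milnor–Wood type for these fibres, and the Nielsen realization problem for surface groups has a positive answer (7.4). Our method does not apply to fibres of dimension two or to the torus as base.

We have to solve the relation of the surface group in prescribed isotopy classes. One generator is chosen to compress everything outside a compact set $R$ into a ball or a handlebody. The set $R$ is a fractal, but its codimension can be made almost two (section 3). The main step is that the germ of a single commutator along such a set can be prescribed arbitrarily (sections 4 and 5). The remaining error is then supported off $R$, so it can be compressed, and it is absorbed in a covering of the base (section 6).

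Compressing supports by gradient flows, and telescoping products of conjugates, are familiar from [2] and [15]. The dimension estimate in 3.2 follows [3] and [6]. The minimization of a dimension count in 4.4 is borrowed from [5].

## 2. Bundles and group extensions

**2.1. Notation.** Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge3$, and $S$ is a closed orientable surface of genus $h\ge2$. We put $G=\operatorname{Diff}(M)$, with the $C^\infty$-topology, and $[x,y]=xyx^{-1}y^{-1}$. An identity holds *near* a set if it holds on a neighborhood of that set.

Let $\tilde G$ be the universal cover of the identity component of $G$. The flow $\mathrm{Fl}^X_t$, $0\le t\le 1$, of a vector field $X$ defines $\exp X\in\tilde G$. For open $U\subset M$, let $G_U\subset\tilde G$ consist of the classes of isotopies with compact support in $U$.

**2.2. The extension of a bundle.** An $M$-bundle over $S$ is associated to a principal $G$-bundle $P$. Fix $u_0\in P$. Let $\Pi$ be the set of homotopy classes, with fixed ends, of paths in $P$ from $u_0$ to points $u_0g$ with $g\in G$. If $\beta$ ends at $u_0g$, let $\alpha\beta$ be $\beta$ followed by the right translate of $\alpha$ by $g$. Since $\pi_2(S)=0$, we get an exact sequence of groups
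$$1\to\tilde G\to\Pi\to\pi_1(S)\to1.\tag1$$

The end point defines a homomorphism $\Pi\to G$. Through it $\Pi$ acts on $M$, and it induces the action of $\Pi$ on $\tilde G$ by conjugation. In particular $xG_Ux^{-1}=G_{xU}$. We topologize $\Pi$ so that $\tilde G$ is an open subgroup. Then $\Pi\to G$ is a local homeomorphism, and isotopies and small perturbations of diffeomorphisms lift to $\Pi$.

**Lemma.** *If (1) splits, then $P$ admits a flat connection.*

*Proof.* Remove from $S$ an open disc $B$ with the base point on its boundary. The rest retracts to a bouquet of circles. So it carries a flat connection for which the horizontal lifts of the generating loops represent the values of the splitting.

The horizontal lift of $\partial B$ is then closed and null-homotopic in $P$. Since $\pi_1(G)\to\pi_1(P)$ is injective, it is null-homotopic in $P|\bar B$. Hence the horizontal section along $\partial B$ extends smoothly over $B$, and we declare it horizontal. ∎

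**2.3. Results on diffeomorphism groups.** Let $U$ be a connected manifold without boundary. The identity component of its group of compactly supported diffeomorphisms is simple, and the universal cover $\Gamma(U)$ of this component is perfect; see [14] and [4]. We need two consequences.

(1) *The elements $\exp X$ generate $\tilde G$.*

They generate a normal subgroup, which maps onto the identity component of $G$ by simplicity. So the quotient is abelian, and hence trivial.

(2) *If $U\cong U'\times\mathbb R$, every element of $\Gamma(U)$ is a product of two commutators.*

By [2], Corollary 2.3, if the conjugates $F^j\Lambda F^{-j}$, $j\ge0$, of a subgroup $\Lambda$ of a group commute pairwise, then every element of $[\Lambda,\Lambda]$ is a product of two commutators in that group. Write the given element as a product of commutators, and let $\Lambda$ be generated by their entries. These are supported in a compact set. Take for $F$ a compactly supported flow along $\mathbb R$ whose iterates move this set to disjoint positions.

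## 3. Thin repellers

**3.1. The target $H$.** Choose a Morse function $\mu$ on $M$ with one local maximum and with critical values ordered by index. Let $\ell$ be a regular value that separates the indices $\le n-2$ from the indices $\ge n-1$. Put $A=\{\mu\le\ell\}$ and $H_1=\{\mu\ge\ell\}$. Then $H_1$ is a handlebody with one $0$-handle and some $1$-handles.

We use two choices of an open set $H$ with $\bar H\subset\operatorname{int}H_1$.

(1) $H=\{\mu>\ell'\}$, with $\ell'$ slightly larger than $\ell$.

(2) $M$ is simply connected and $H$ is a coordinate ball. If $n=3$, then $M$ is a sphere by Perelman's theorem, and we take $\mu$ with two critical points.

In both cases *every embedding of $H_1$ into $M$ can be isotoped into $H$.* Indeed, shrink $H_1$ towards its core graph. In case (1) a generic graph misses the descending manifolds of the critical points in $A$, which have dimension at most $n-2$. So the upward flow carries it into $H$. In case (2) with $n\ge4$ the graph is null-homotopic, and homotopic embeddings of graphs are isotopic by general position. In case (2) with $n=3$, the set $H_1$ is a ball.

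We put $\kappa=7/4$. A compact set $Z\subset M$ is called *thin* if its upper box dimension is less than $n-\kappa$. Diffeomorphic images and finite unions of thin sets are thin. A thin set is nowhere dense, and its complement is connected.

**3.2. Lemma.** *Every isotopy class in $G$ contains an element $a$ with $a(\bar H)\subset H$ for which*
$$R=\bigcap_{k\ge0}a^{-k}(M\setminus H)$$
*is thin. In case 3.1(2) we may also assume that $a|H$ is a linear contraction.*

Note that $aR=R$. Also, every compact set disjoint from $R$ is mapped into $H$ by all large powers of $a$.

*Proof.* Choose $a_0$ in the given class with $a_0(H_1)\subset H$. Choose a downward gradient-like field which, in Morse charts at the critical points in $A$, has the form
$$\sum_{i\le k}x_i\partial_i-8n\sum_{i>k}x_i\partial_i,\qquad k\le n-2.$$
Let $\sigma_t$ be its flow, and define $a$ by $a^{-1}=\sigma_t\circ a_0^{-1}$ with $t$ large. Then $a^{-1}(M\setminus H)\subset A$, so $a(\bar H)\subset H$.

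Use a Riemannian metric which is Euclidean in these charts. For a linear map with singular values $\alpha_1\ge\dots\ge\alpha_n$ put
$$\omega=\alpha_1\cdots\alpha_{n-2}\,\alpha_{n-1}^{1/8},\qquad s=n-2+\tfrac18 .$$
The function $\omega$ is submultiplicative. Along an orbit in $A$, the quantity $\log\omega(T\sigma_t)$ decreases at rate at least $1$ inside the charts and grows at a bounded rate elsewhere. The time spent outside the charts is bounded. Hence
$$\omega(T_xa^{-1})\le Ce^{-t}\qquad\text{for }x\in R.$$
Here and below $C$ denotes constants independent of $t$.

The singular values of $T_xa^{-1}$ are at least $e^{-Ct}$, and $\alpha_{n-1}^s\le\omega$. So for large $t$ the set $R$ is the union of the sets
$$R_i=\{x\in R:2^{-i-1}<\alpha_{n-1}(T_xa^{-1})\le2^{-i}\},\qquad1\le i\le Ct.$$

Let $\nu(\delta)$ be the least number of balls of radius $\delta$ that cover $R$. We cover $R_i$ by $\nu(2^i\delta)$ balls of radius $2^{i+1}\delta$ with centres in $R_i$. For small $\delta$, the image of such a ball under $a^{-1}$ lies within distance $\delta$ of an ellipsoid with semi-axes $2^{i+1}\delta\alpha_j$. This image is covered by at most
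$$C\prod_{j\le n-2}(2^i\alpha_j)\le C\,2^{is}e^{-t}$$
balls of radius $\delta$. Since $R=a^{-1}R$, we obtain
$$\delta^s\nu(\delta)\le Cte^{-t}\max_{1\le i\le Ct}(2^i\delta)^s\nu(2^i\delta).$$
Fix $t$ with $Cte^{-t}\le1$. Iterating the inequality shows that $\delta^s\nu(\delta)$ is bounded as $\delta\to0$. So $R$ has upper box dimension at most $s<n-\kappa$.

In case 3.1(2), the disc theorem lets us make $a|H$ a linear contraction by composing $a$ on the left with an isotopy supported in $H$. This changes neither $a^{-1}$ on $M\setminus H$ nor $R$. ∎

## 4. Generic pairs

In this section $Z\subset M$ is a fixed thin set.

**4.1. Definition.** Let $f\in G$ and let $Y$ be a vector field. By an *orbit* we mean an orbit of the flow of $Y$.

Let $Q\subset M$ be finite. An *edge* of $Q$ is a pair $(x,fx)$ of points of $Q$, and $fx$ is its *head*. Let $e(Q)$ be the number of edges and $o(Q)$ the number of orbits meeting $Q$. Put
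$$D(Q)=|Q|+(n-1)\,o(Q)-n\,e(Q)-\kappa\,|Q\cap Z|.$$
We call $(f,Y)$ *generic* if $D(Q)\ge0$ for all finite $Q$.

**4.2. Lemma.**

(1) *For every vector field $Y_0$, the pairs $(f,g)$ for which $(f,g_*Y_0)$ is generic are dense in $G\times G$.*

(2) *The $f$ with $Z\cap fZ\cap\dots\cap f^nZ=\emptyset$ are dense in $G$.*

*Proof.* (1) Suppose that $Q=\{y_1,\dots,y_N\}$ has $D(Q)<0$. Let it meet $o$ orbits and have $e$ edges and $z$ points in $Z$. The points $x_i=g^{-1}y_i$ are described by $o$ base points and $N-o$ flow times of $Y_0$.

Together with the $y_i$, these data form a point of the open set
$$\Omega\subset M^o\times\mathbb R^{N-o}\times M^N$$
on which the $x_i$ are distinct and the $y_i$ are distinct. This point lies in the subset $\Omega_Z$ where $z$ specified $y_i$ belong to $Z$. The Hausdorff dimension of $\Omega_Z$ is at most
$$no+N-o+nN-\kappa z=D(Q)+n(N+e)<n(N+e).$$
Moreover the point solves $N+e$ equations in $M$: the equations $g(x_i)=y_i$, and $f(y_i)=y_j$ for each edge.

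There are countably many such systems, and each $\Omega_Z$ is $\sigma$-compact. By Baire's theorem it suffices to show that, for compact $K\subset\Omega_Z$, the pairs $(f,g)$ without a solution in $K$ form an open dense set. Openness is clear.

For density, note that $g$ and $f$ are each evaluated at distinct points. So any pair lies in a smooth finite dimensional family $(f_\lambda,g_\lambda)$, $\lambda\in\Lambda$, for which the left hand sides of the equations depend submersively on $\lambda$ at all points near $K$. The solutions then form a manifold that submerses to $\Omega$ with fibres of dimension $\dim\Lambda-n(N+e)$. Its part over $K$ has Hausdorff dimension less than $\dim\Lambda$, and so it projects to a null set in $\Lambda$.

(2) Take $Y_0=0$. If $Q=\{x,fx,\dots,f^nx\}$ lies in $Z$, then $D(Q)<0$, whether or not $x$ is periodic. ∎

For the rest of this section $(f,Y)$ is generic. We call an orbit *active* if it meets both $Z$ and $f^{-1}Z$. We write $\gamma\to\gamma'$ if $f^i\gamma$ meets $\gamma'$ for some $i\ge1$.

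**4.3. Lemma.** *There is no cycle $\gamma_1\to\dots\to\gamma_l\to\gamma_1$, $l\ge1$, of active orbits.*

*Proof.* Take a cycle given by paths $x_s,fx_s,\dots,f^{i_s}x_s=y_{s+1}$ with $x_s,y_s\in\gamma_s$, indices modulo $l$, and with $\sum i_s$ minimal. Then the $\gamma_s$ are distinct, and the interior points of the paths lie on none of them.

Choose $z_s,z_s'\in\gamma_s$ with $z_s\in Z$ and $fz_s'\in Z$. Let $Q$ consist of the paths and the points $z_s$, $z'_s$, $fz_s'$.

We compute $D(Q)$ by charging each edge to its head.

- A point of $Q$ off the $\gamma_s$ is a head. Together with its orbit it contributes at most $1+(n-1)-n=0$.
- The point $y_s$, together with $\gamma_s$, contributes $0$.
- Any other point on $\gamma_s$ contributes $1-n$ if it is a head. Otherwise it contributes $1$ and is one of $x_s,z_s,z_s'$.

Allowing $1$ for each of these $3l$ names gives $D(Q)\le3l-\kappa|Q\cap Z|$.

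Suppose there are $k$ coincidences $fz'_s=z_t$, so that $|Q\cap Z|\ge2l-k$. Each coincidence improves the allowance by at least $2$. If $z_t\ne y_t$, then $z_t$ is a head and contributes $1-n$ instead of $1$. If $z_t=y_t$, the name $z_t$ is superfluous. In that case $z_s'$ precedes $y_t$ on a path and lies on $\gamma_s$, so $z'_s=x_s$, and the name $z_s'$ is superfluous too.

Different coincidences involve different $s$ and different $t$. Hence
$$D(Q)\le3l-2k-\kappa(2l-k)\le(3-2\kappa)l<0,$$
a contradiction. ∎

**4.4. Lemma.** *For compact $K$ put $[K]=\bigcup_{|t|\le1}\mathrm{Fl}^Y_t(K)$. Define compact sets*
$$W_0=[Z],\qquad W_{k+1}=W_k\cap\bigl[\,W_k\cap f^{-k-1}(Z\cup fW_1\cup\dots\cup f^kW_k)\,\bigr].$$
*Then $W_k=\emptyset$ for large $k$.*

*Proof.* Every orbit meeting $W_1$ is active. Call an orbit *deep* if it meets every $W_k$.

If the lemma fails, there is a point in all $W_k$. Since $D$ takes nonnegative values in $\frac14\mathbb Z$, there is a finite set $Q_0$ that contains this point and has minimal $D$ among all such sets. No enlargement of $Q_0$ lowers $D$.

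**Claim.** *Let $x$ lie on an active orbit that meets $Q_0$. Let $y=f^ix$, $i\ge1$, lie in $Z$ or on an active orbit. Then $y\in Q_0$.*

Suppose not. By 4.3, $x$ is not periodic under $f$. Add $x,fx,\dots,y$ to $Q_0$ in turn. Adding $x$ costs at most $1$. Each later new point comes with a new edge, and so costs at most $0$. The point $y$ is new. There are three cases.

- If $y\in Z$, the total cost is at most $1-\kappa<0$.
- If the orbit $\gamma'$ of $y$ was present before $y$ was added, the total cost is at most $1+(1-n)<0$.
- Otherwise $\gamma'$ is active, it meets the present set only in $y$, and $y\notin Z$. Add a point $z\in\gamma'\cap Z$, at cost at most $1-\kappa$. Then add a point $z'\in\gamma'$ with $fz'\in Z$, at cost at most $1$, and add $fz'$. The edge $(z',fz')$ has not been counted so far. Together with this edge, the point $fz'$ costs at most $-\kappa$, whether or not it is new. The total is at most $3-2\kappa<0$.

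Each case contradicts minimality, and the claim follows.

Now let $\gamma$ be a deep orbit meeting $Q_0$. By the definition of $W_k$, for every $k\ge1$ there are $x_k\in\gamma$ and $1\le i_k\le k$ such that $y_k=f^{i_k}x_k$ satisfies
$$y_k\in Z\ \text{ if }i_k=k,\qquad y_k\in W_{k-i_k}\ \text{ if }i_k<k.$$
By the claim, $y_k\in Q_0$. So $y_k$ equals a fixed $y\in Q_0$ for infinitely many $k$.

If two of the corresponding $i_k$ were different, we would have $\gamma\to\gamma$, which 4.3 excludes. So they are all equal, and $y$ lies in $W_j$ for arbitrarily large $j$. Thus $\gamma\to\gamma'$ for a deep orbit $\gamma'$ meeting $Q_0$.

Only finitely many orbits meet $Q_0$, so we obtain a cycle of active orbits. This contradicts 4.3. ∎

**4.5. Theorem.** *Let $f\in\Pi$, and suppose that its image in $G$ forms a generic pair with $Y$. Then there is $u\in\tilde G$ with*
$$u^{-1}fu\in f\cdot\exp(Y)\cdot G_{M\setminus Z}.$$

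*Proof.* For $\eta>0$ we construct smooth functions $\rho_k:M\to[0,1]$. Let $\rho_0$ be $1$ near $[Z]$ and supported in the $\eta$-neighborhood of $[Z]$. Given $\rho_0,\dots,\rho_k$, put
$$K_k=Z\cup\bigcup_{j=1}^kf^j(\operatorname{supp}\rho_j),\qquad C_k=[\operatorname{supp}\rho_k\cap f^{-k-1}K_k].$$
Let $\rho_{k+1}=\chi_k\rho_k$, where $\chi_k:M\to[0,1]$ is $1$ near $C_k$ and is supported in the $\eta$-neighborhood of $C_k$.

By induction and compactness, $\operatorname{supp}\rho_k$ lies in any given neighborhood of $W_k$ once $\eta$ is small. By 4.4 we may therefore fix $m$ and $\eta$ with $\rho_{m+1}=0$.

For $0\le t\le1$ put
$$p_k=f^k\circ\mathrm{Fl}^{\rho_kY}_{-t}\circ f^{-k}.$$
The following statements hold on neighborhoods independent of $t$.

(1) $p_0\circ\mathrm{Fl}^Y_t$ is the identity near $Z$, because $\rho_0=1$ near $[Z]$.

(2) $p_k(K_{k-1})\subset K_k$ for $k\ge1$, because $p_k$ is supported in $f^k(\operatorname{supp}\rho_k)$.

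(3) $p_{k+1}=fp_kf^{-1}$ near $K_k$.

For (3) we compare the flows of $\rho_kY$ and $\rho_{k+1}Y$ near a point $x\in f^{-k-1}K_k$. If $x\notin\operatorname{supp}\rho_k$, both are stationary there. Otherwise the trajectory of $x$ stays in $C_k$, and the two fields agree near $C_k$.

Put $v_t=p_m\cdots p_0$. Since $p_{m+1}$ is the identity, (1)–(3) give
$$v_t\circ\mathrm{Fl}^Y_t=p_{m+1}\cdots p_1=fv_tf^{-1}\qquad\text{near }Z.$$
So the class $v\in\tilde G$ of this isotopy satisfies $fvf^{-1}\in v\exp(Y)\,G_{M\setminus Z}$. For $u=fvf^{-1}$ we have $u^{-1}fu=fv^{-1}(fvf^{-1})$, and the assertion follows. ∎

## 5. Prescribing a commutator

**5.1. Lemma.** *Let $Z'\subset M$ be compact, and let $d_0\in G$ satisfy $Z'\cap d_0Z'\cap\dots\cap d_0^nZ'=\emptyset$. Let $U$ be a neighborhood of $d_0Z'$. For $d_1,d_2$ close to $d_0$ there is $v\in G$, supported in $U$, with*
$$vd_1v^{-1}=d_2\qquad\text{near }Z'.$$
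*Moreover $v$ tends to the identity as $d_1,d_2\to d_0$.*

*Proof.* Choose $\chi:M\to[0,1]$ equal to $1$ near $d_0Z'$, with support $K\subset U$ so small that $K\cap d_0K\cap\dots\cap d_0^nK=\emptyset$. The same then holds with $d_1$ in place of $d_0$. Using a Riemannian exponential map $\operatorname{Exp}$, put $v_0=\mathrm{Id}$ and
$$v_{k+1}(y)=\operatorname{Exp}_y\bigl(\chi(y)\operatorname{Exp}_y^{-1}(d_2v_kd_1^{-1}y)\bigr).$$
For $k\le n+1$ these maps are close to the identity, and hence they are diffeomorphisms.

Off $K$ we have $v_k(y)=y$. On $K$ the value $v_{k+1}(y)$ depends on $v_k$ only through $v_k(d_1^{-1}y)$. One of the points $y,d_1^{-1}y,\dots,d_1^{-n}y$ lies off $K$, so $v_{n+1}=v_n$.

Thus $v=v_n$ satisfies $v=d_2vd_1^{-1}$ where $\chi=1$. Equivalently, $vd_1v^{-1}=d_2$ on $vd_1^{-1}\{\chi=1\}$, which is a neighborhood of $Z'$. ∎

For $c,d\in\Pi$ we write $w(c,d)=d^{-1}cdc^{-1}=[d^{-1},c]$.

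**5.2. Theorem.** *Let $Z$ be thin, let $c,d\in\Pi$, and let $w_1\in w(c,d)\tilde G$. Then $c$ and $d$ can be changed within their cosets modulo $\tilde G$ so that*
$$w(c,d)\in w_1G_{M\setminus Z}.$$
*If a point $p\notin w_1Z$ is given, we can also achieve $p\notin dw_1Z\cup c^{-1}Z\cup dc^{-1}Z$.*

*Proof.* Call a triple $(c,d,\hat w)$ *admissible* if $w(c,d)\in\hat wG_{M\setminus Z}$. If it is admissible, then for any $c',d'$ so is
$$\bigl(c',\ d',\ w(c',d')\,w(c,d)^{-1}\hat w\bigr).\tag1$$
So we may perturb $c$ and $d$ freely, at the price of a small change of $\hat w$.

*Step 1.* Put $Z'=w_1Z$. By 4.2(2) we may perturb $d$ to an element $d_0$ that satisfies the hypothesis of 5.1 and has $p\notin d_0Z'$. Choose the set $U$ of 5.1 with $p\notin U$. We start from the admissible triple $(c,d_0,w(c,d_0))$.

*Step 2.* Let $(c,d,\hat w)$ be admissible and let $X$ be a vector field. We find an admissible triple whose second and third entries are arbitrarily close to $d$ and $\exp(X)\hat w$.

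Put $w=w(c,d)$ and $Y_0=(w^{-1})_*X$. By 4.2(1) choose $f$ close to $cdc^{-1}$ and $Y$ close to $Y_0$ such that $(f,Y)$ is generic. Let $d'=c^{-1}fc$ and $w'=w(c,d')=d'^{-1}f$. By (1) there is an admissible triple $(c,d',\hat w')$ with $\hat w'$ close to $\hat w$. With $u$ from 4.5 we get
$$w(u^{-1}c,d')=d'^{-1}u^{-1}fu\in w'\exp(Y)\,G_{M\setminus Z}=\exp(w'_*Y)\,\hat w'\,G_{M\setminus Z}.$$
Since $w'_*Y$ is close to $X$, this gives the required triple.

*Step 3.* By 2.3(1) we can write
$$w_1=\exp(X_l)\cdots\exp(X_1)\,w(c,d_0).$$
After $l$ applications of Step 2 we have an admissible triple $(c,d,\hat w)$ with $d$ as close to $d_0$, and $\hat w$ as close to $w_1$, as we wish. By one more perturbation of $c$, using (1), we also get $p\notin c^{-1}Z\cup dc^{-1}Z$.

*Step 4.* Apply 5.1 to $d_1=d$ and $d_2=d\hat ww_1^{-1}$, and lift $v$ to an element of $\tilde G$ close to $1$. Put $d'=vdv^{-1}$ and $c'=cv^{-1}$.

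The element $d'^{-1}d_2\in\tilde G$ is close to $1$, and it acts as the identity near $Z'$. The isotopy along short geodesics shows that it lies in $G_{M\setminus Z'}$. Since $c'd'c'^{-1}=cdc^{-1}$, we get
$$w_1^{-1}w(c',d')=w_1^{-1}(d'^{-1}d_2)w_1\cdot\hat w^{-1}w(c,d)\in G_{M\setminus Z}.$$

Finally, $c'^{-1}Z=vc^{-1}Z$ and $d'c'^{-1}Z=vdc^{-1}Z$. These sets miss $p$ because $v(p)=p$. The set $d'Z'$ misses $p$ because $d'$ is close to $d_0$. ∎

## 6. Moving and absorbing the error

**6.1. Lemma.** *Let $a,b\in\Pi$, where $a$ acts as in 3.2. Let $w\in[b,a]\,G_{M\setminus abR}$ and $k\ge0$. Then there are $a'\in a\tilde G$, $b'\in b\tilde G$ and $\theta\in G_{a^kH}$ with $[b',a']=w\theta$.*

*Proof.* Write $w=[b,a]\,(ab)\varepsilon(ab)^{-1}$ with $\varepsilon\in G_{M\setminus R}$. Then $wa=b(a\varepsilon)b^{-1}$.

For $\varepsilon'=a\varepsilon a^{-1}$ we have $a\varepsilon=\varepsilon'(a\varepsilon')\varepsilon'^{-1}$. Repeating this, we see that $a\varepsilon$ is conjugate by an element of $\tilde G$ to
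$$a'=\eta a,\qquad \eta=a^N\varepsilon a^{-N}.$$
For large $N$ we have $\eta\in G_{a^kH}$. So $wa=b'a'b'^{-1}$ for some $b'\in b\tilde G$, and $[b',a']=w\eta^{-1}$. ∎

**6.2. Adapted elements.** Let $F$ be a compact orientable surface with one boundary circle and with a base point on that circle. Let $r$ be the boundary word in standard generators of $\pi_1(F)$.

Let $\hat F\to F$ be a connected covering, possibly infinite, which contains a subsurface of genus two. Let $\Omega$ be its fibre over the base point, and fix a point $1\in\Omega$. The group $\pi_1(F)$ acts on $\Omega$.

Let elements $x_j\in\Pi$ be given, one for each generator, and let $x_j$ act on $\Omega$ as that generator does. Let $V\cong V'\times\mathbb R$ be a connected $n$-manifold. We say that the $x_j$ are *adapted on* $\Omega_0\subset\Omega$ if there are embeddings $\iota_q:V\to M$, $q\in\Omega_0$, with disjoint images, such that
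$$x_j\circ\iota_q=\iota_{x_jq}\qquad\text{whenever }q,\ x_jq\in\Omega_0.$$

**Lemma.** *There is a finite set $\Omega_0\ni1$, depending only on the pointed covering, with the following property. If the $x_j$ are adapted on $\Omega_0$ and $\theta\in G_{\iota_1V}$, then there are $x_j'\in x_j\tilde G$ with $r(x')=r(x)\theta$.*

*Proof.* The points of $\Omega$ cut $\partial\hat F$ into arcs, which are the lifts of $r$. Let $\beta$ be the arc that starts at $1$. Choose a compact subsurface $F'\subset\hat F$ of genus two, bounded by a segment in the interior of $\beta$ and a properly embedded arc.

Only finitely many lifts of the generating loops meet $F'$. Let $\Omega_0$ consist of $1$ and of all points within word distance $|r|$ of the ends of these lifts.

By 2.3(2), $\theta=(\iota_1)_*\theta_0$, where $\theta_0\in\Gamma(V)$ is a product of two commutators. Collapse the closure of $\hat F\setminus F'$ to a point. The result is a surface of genus two with one boundary circle. Its fundamental group has a homomorphism to $\Gamma(V)$ that sends the image of $\beta$ to $\theta_0$.

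In this way every path in $\hat F$ with ends in $\Omega$ receives a label in $\Gamma(V)$, and labels are multiplicative. The arc $\beta$ has label $\theta_0$, and all other boundary arcs have label $1$.

Let $\xi_{j,q}$ be the label of the lift of the $j$-th generator that starts at $q$, and put
$$x_j'=x_j\prod_{q\in\Omega_0}(\iota_q)_*\xi_{j,q}.$$
Elements supported in different sets $\iota_qV$ commute. Moreover
$$x_j\,\bigl((\iota_q)_*\xi\bigr)\,x_j^{-1}=(\iota_{x_jq})_*\xi\qquad\text{for }q,\ x_jq\in\Omega_0.$$
Expand $r(x')$ and move all letters $x_j^{\pm1}$ to the left. By the choice of $\Omega_0$, the last formula applies at each move of a nontrivial label. The result is $r(x)$ times the product, over $q$, of $(\iota_q)_*$ applied to the label of the boundary arc starting at $q$. This equals $r(x)\theta$. ∎

## 7. Existence of flat connections

In the two proofs below, generators of $\pi_1(S)$ and their lifts to $\Pi$ are denoted by the same letters. By 2.2 it suffices to find lifts that satisfy the surface relation.

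**7.1. Theorem.** *Let $M$ be a closed simply connected manifold of dimension at least three. Every smooth $M$-bundle over a closed orientable surface of genus at least two admits a flat connection.*

*Proof.* Choose standard generators such that the relation reads
$$[b,a]=\tau\,w(c,d),$$
where $\tau$ is a product of $h-2$ commutators of the other generators. We can arrange that $c$ and $d$ preserve the orientation of $M$. Indeed, the orientation character of the monodromy is either trivial or dual to a nonseparating simple closed curve, and we take the handle of $c,d$ disjoint from that curve.

Let $H$ be a ball as in 3.1(2). Lift $a$ as in 3.2, so that $a|H$ is a linear contraction with fixed point $p$. Lift the other generators arbitrarily, and put
$$Z=abR,\qquad w_1=\tau^{-1}[b,a].$$
Then $w_1Z=\tau^{-1}bR$. After perturbing $b$ we have $p\notin Z\cup w_1Z$. Now choose $c,d$ by 5.2, including its last assertion.

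The germ of $w(c,d)$ along $Z$ depends only on the germs of $c$ and $d$ along the thin sets
$$Z_c=c^{-1}Z\cup dc^{-1}Z,\qquad Z_d=c^{-1}Z\cup w_1Z,$$
respectively. So we may multiply $c$ and $d$ on the right by elements of $G_{M\setminus Z_c}$ and $G_{M\setminus Z_d}$ without losing the relation $w(c,d)\in w_1G_{M\setminus Z}$. Since
$$cZ_c=Z\cup dw_1Z,\qquad dZ_d=dc^{-1}Z\cup dw_1Z,$$
the point $p$ lies in none of $Z_c$, $cZ_c$, $Z_d$, $dZ_d$.

Choose positively oriented embeddings $\iota_1,\iota_2,\iota_3$ of a closed ball, with disjoint images close to $p$, and with $\iota_1$ centred at $p$. The manifolds $M\setminus Z_c$ and $M\setminus Z_d$ are connected. By the disc theorem, the permitted changes of $c$ and $d$ can be chosen so that $c$ permutes the $\iota_q$ as the transposition $(12)$, and $d$ permutes them as $(13)$.

These permutations define a threefold covering of the one-holed torus. It has connected boundary and Euler characteristic $-3$, so it has genus two. The elements $d^{-1},c$ are adapted to this covering, with $V$ the open ball.

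We have $\tau w(c,d)\in[b,a]\,G_{M\setminus abR}$. Choose $k$ with $a^kH\subset\iota_1V$. By 6.1 there are $a',b'$ and $\theta\in G_{\iota_1V}$ with
$$[b',a']=\tau\,w(c,d)\,\theta.$$
By 6.2 there are $c',d'$ with $w(c',d')=w(c,d)\theta$. Thus $[b',a']=\tau\,w(c',d')$. ∎

**7.2. Theorem.** *Consider a smooth bundle over $S$ whose fibre $M$ is closed and connected of dimension $n\ge4$. Let $F\subset S$ be a subsurface of genus $h-2$ with one boundary circle, and let $L_0$ be the kernel of the monodromy*
$$\pi_1(F)\to\operatorname{Out}(\pi_1M).$$
*If the covering of $F$ belonging to $L_0$ is not planar, then the bundle admits a flat connection.*

*Proof.* Choose generators such that the relation reads
$$[b,a]=w(c,d)\,r(x),$$
where the $x_j$ generate $\pi_1(F)$ and $r$ is its boundary word. Let $H$ be as in 3.1(1). It is the interior of a $1$-handlebody of dimension at least four, so it has the form $H'\times\mathbb R$.

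We first construct adapted lifts of the $x_j$. Since $n\ge4$, a free homotopy class of maps $\bar H\to M$ contains only finitely many isotopy classes of embeddings. Indeed, homotopic embeddings of the core graph are isotopic. What remains is an orientation of the $0$-handle and, for each $1$-handle, a framing, which varies over the finite group $\pi_1SO(n-1)$.

The group $L_0$ fixes the free homotopy class of the inclusion of $\bar H$. So a subgroup $L\subset L_0$ of finite index fixes its isotopy class.

The covering belonging to $L_0$ contains a one-holed torus, whose fundamental group is a free factor of $L_0$. So the threefold covering used in 7.1 extends over the whole of that covering. Finite coverings do not lower the genus. After shrinking $L$ by a finite index, we may therefore assume that the covering $\hat F$ belonging to $L$ contains a subsurface of genus two.

Each $q\in\Omega=\pi_1(F)/L$ now determines an isotopy class of embeddings of $\bar H$. Let $\Omega_0$ be as in 6.2. By general position of the core graphs, choose representatives $\iota_q$, $q\in\Omega_0$, with disjoint images. After an ambient isotopy, $\iota_1$ is the inclusion.

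For fixed $j$, let $q$ run through the points with $q,x_jq\in\Omega_0$. The families $(x_j\circ\iota_q)$ and $(\iota_{x_jq})$ are isotopic member by member. They are then isotopic as families, because generic one-parameter families of graphs are disjoint in dimension at least four. By isotopy extension we may choose the lifts $x_j$ adapted on $\Omega_0$, with $V=H$.

Lift $a$ as in 3.2, and lift $b$ arbitrarily. Apply 5.2 with
$$Z=r(x)abR,\qquad w_1=[b,a]\,r(x)^{-1}.$$
This gives $w(c,d)\,r(x)\in[b,a]\,G_{M\setminus abR}$. By 6.1 and 6.2 there are $a',b'$, an element $\theta\in G_H$, and lifts $x'_j$ with
$$[b',a']=w(c,d)\,r(x)\,\theta=w(c,d)\,r(x').\qquad∎$$

**7.3. Corollary.** *Consider a smooth bundle over $S$ with closed connected fibre $M$ of dimension at least four. Let $\Delta$ be the image of $\pi_1(S)$ in $\operatorname{Out}(\pi_1M)$. The bundle admits a flat connection in each of the following cases.*

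(1) *$h\ge3$ and $\Delta$ is finite.*

(2) *$h\ge4$ and $\Delta$ contains no nonabelian free subgroup.*

*Proof.* (1) A finite covering of a surface of positive genus is not planar, so 7.2 applies.

(2) Maskit's planarity theorem [11] says that the subgroup belonging to a planar regular covering of an orientable surface of finite type is normally generated by powers of finitely many disjoint simple loops.

Suppose that the covering in 7.2 is planar. Cap off $\partial F$ with a disc. The loops given by Maskit's theorem then bound discs in some handlebody of genus $h-2$. So $\pi_1(F)/L_0\subset\Delta$ maps onto a free group of rank $h-2\ge2$, and hence contains such a group. This contradicts the assumption. ∎

Case (1) applies to all bundles whose fibre has finite fundamental group or, by Mostow rigidity, is a closed hyperbolic manifold, always in dimension at least four.

**7.4. Corollary.** *Let $M$ be closed and simply connected of dimension at least three, and let $h\ge2$. Every homomorphism $\pi_1(S)\to\pi_0\operatorname{Diff}(M)$ lifts to a homomorphism $\pi_1(S)\to\operatorname{Diff}(M)$. The same holds for other closed connected $M$ of dimension at least four under either hypothesis of 7.3.*

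*Proof.* Represent the generators by diffeomorphisms. The surface relation then holds up to isotopy, and such an isotopy defines a bundle over $S$ with the given monodromy. The holonomy of a flat connection on this bundle is the required lift. ∎
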